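# A proof of Mader's conjecture on highly connected subgraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Mader's 1979 conjecture in its exact form: a graph with $n\ge k^2+k$ vertices and no $(k+1)$-connected subgraph has at most $\frac32(k-\frac13)(n-k)$ edges. Moreover, every graph of average degree at least $3k-1$ has a $(k+1)$-connected subgraph. Both bounds are sharp. The proof is an induction that carries a positive semidefinite matrix in place of an edge count.

We also show that minimum degree $\delta>\sqrt{k(n-k)}+k-1$ forces a vertex partition into at most $(n-k)/(\delta-k+1)$ parts, each inducing a $(k+1)$-connected graph. This is a conjecture of Borozan et al., up to an additive term of at most $k-1$ in the degree. We show that an additive term of order $k$ is necessary.

## 1. Introduction

Graphs are finite and simple, and $k$ is a positive integer. A graph is *$(k+1)$-connected* if it has at least $k+2$ vertices and stays connected when any set of at most $k$ vertices is deleted.

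### 1.1 Mader's conjecture

Mader [8] proved in 1972 that average degree $4k$ forces a $(k+1)$-connected subgraph. In 1979 he conjectured the sharp bound.

**Conjecture (Mader [9]).** For $n$ sufficiently large in terms of $k$, an $n$-vertex graph with no $(k+1)$-connected subgraph has at most $\frac{3k-1}{2}(n-k)$ edges.

His construction attains this bound whenever $k$ divides $n$: join an independent set of $k$ vertices completely to a disjoint union of copies of $K_k$.

Mader proved the conjecture for $k\le6$. For general $k$ and large $n$, an average degree of $ck$ was known to suffice for the following values of $c$.

| Source | $c$ |
|---|---|
| Mader [8, 9] | $2+\sqrt2\approx3.414$ |
| Yuster [10] | $193/60\approx3.217$ |
| Bernshteyn and Kostochka [1] | $19/6\approx3.167$ |
| Krone [5] | $3.109$ |

Krone [6] also proved that *minimum* degree $3k-1$ suffices. Carmesin [3] studied the version in which the subgraph must have more than $2k$ vertices. Ma, Xie and Zheng [7] showed that the extremal number has the form $c_kn+O_k(1)$.

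We prove the conjecture.

**Theorem 1.** Let $G$ be an $n$-vertex graph with no $(k+1)$-connected subgraph.

1. If $n\ge k^2+k$, then
$$e(G)\le\frac{3k-1}{2}(n-k).$$
2. If $n\ge2k$, then
$$e(G)\le\frac{3k-1}{2}(n-k)+\frac{(k^2+k-n)^2}{4k(n-k)}.$$
3. For every $n\ge1$, the average degree of $G$ is less than $3k-1$.

The threshold $k^2+k$ is best possible up to a factor $2+o(1)$; see Section 4. The same proof also controls the order of the subgraph.

**Theorem 2.** Let $1/k\le\sigma\le1$. Every graph of average degree at least $(3+\sigma^2/2)k-1$ has a $(k+1)$-connected subgraph on more than $(1+\sigma)k$ vertices.

For $\sigma=0.2$ the coefficient is $3.02$, compared with $3.109$ in [5]. For $\sigma$ near $1$ the bounds in [5] are better.

### 1.2 Partitions into highly connected subgraphs

Following Ferrara, Magnant and Wenger [4], Borozan et al. [2] asked which minimum degree $\delta$ forces a partition of the vertex set into sets inducing $(k+1)$-connected graphs. They conjectured that $\delta\ge\sqrt{kn}$ gives such a partition with at most $(n-k)/(\delta-k+1)$ parts. This number of parts would be best possible.

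They proved the case $k=1$. For general $k$ they used Yuster's bound to show that $\delta\ge\sqrt{ckn}$ gives at most $cn/\delta$ parts, where $c=2123/180$. They also noted that the constant in the degree condition can be lowered to $193/30$, with a different bound on the number of parts.

A separate argument gives the optimal constant $1$ and exactly the conjectured number of parts.

**Theorem 3.** Let $G$ have $n>k$ vertices and minimum degree $\delta>\sqrt{k(n-k)}+k-1$. Then $V(G)$ has a partition into at most $\frac{n-k}{\delta-k+1}$ sets, each inducing a $(k+1)$-connected graph.

In Section 5 we also show that $\delta\ge\sqrt{kn}$ does not suffice for any $k\ge3$, even for arbitrarily large $n$.

### 1.3 Method and notation

A *$k$-separation* of $G$ is a partition $(A,T,B)$ of $V(G)$ in which $|T|=k$, the sets $A$ and $B$ are nonempty, and no edge joins $A$ to $B$. Its *sides* are $G[A\cup T]$ and $G[B\cup T]$. A graph on at least $k+2$ vertices that is not $(k+1)$-connected has a $k$-separation, since a smaller separator can be enlarged.

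The *excess* of an $n$-vertex graph is $n-k$. The two sides have excesses $|A|$ and $|B|$, which add up to the excess of $G$.

The difficulty in Mader's problem is that the conjectured bound fails for small graphs, so it cannot be applied to a small side. We instead bound the edge count by the cost of a positive semidefinite matrix. Section 2 represents the vertices by vectors, which handles sides of excess less than $k$. Section 3 glues the matrices of the two sides, sharing $T$ between them in proportion to their excesses.

Recursive separation is common to the earlier work on this problem. Krone [5] also counts ordered pairs with loops, and strengthens the induction by a quadratic term that is combined across separations by the Cauchy–Schwarz inequality. His term ranges over families of disjoint vertex sets. The semidefinite formulation and Lemma 4 are what allow us to reach the constant $3$.

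Write $u\sim v$ if $u=v$ or $uv$ is an edge. **All sums over pairs are over ordered pairs**, so there are $2e(G)+n$ pairs with $u\sim v$. For symmetric matrices, $M\succeq N$ means that $M-N$ is positive semidefinite. The all-ones vector is $\mathbf 1$.

In Sections 2 and 3, fix a real number $\ell$ with $1\le\ell\le k$. Let $\mathcal F$ be the class of graphs with no $(k+1)$-connected subgraph on more than $k+\ell$ vertices. Mader's problem is the case $\ell=1$. The class $\mathcal F$ is closed under taking subgraphs, and each member of excess greater than $\ell$ has a $k$-separation.

## 2. A vector representation

**Lemma 4.** Let $G\in\mathcal F$ have excess $x\ge1$, and give each vertex $v$ a weight $s_v>0$. There are vectors $y_v$ in a Euclidean space such that, with $\gamma_{uv}=1+\langle y_u,y_v\rangle$:

1. $\sum_v s_vy_v=0$;
2. $\gamma_{uv}\ge0$ for all $u,v$, and $\gamma_{uv}\ge1$ whenever $u\sim v$;
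3. $\displaystyle\sum_{u\sim v}\frac1{\gamma_{uv}}\le k^2+2kx+\ell^2$.

*Proof.* We use induction on $x$. If $x\le\ell$, take every $y_v=0$. The sum in (3) is then at most $(k+x)^2\le k^2+2kx+\ell^2$.

Otherwise take a $k$-separation $(A,T,B)$, and put $a=|A|$ and $b=|B|$. Write $s(A)$ and $s(B)$ for the total weights, and let
$$p=\frac{s(A)}{s(A)+s(B)},\qquad q=1-p.$$
Apply induction to $G[A\cup T]$ with weights $s_v$ on $A$ and $ps_v$ on $T$, obtaining $y'$ and $\gamma'$. Apply it to $G[B\cup T]$ with weights $s_v$ on $B$ and $qs_v$ on $T$, obtaining $y''$ and $\gamma''$. In the orthogonal sum of the two spaces and $\mathbb R$, define
$$
y_v=\begin{cases}
\big(y'_v/\sqrt p,\ 0,\ \sqrt{q/p}\,\big)&v\in A,\\[2pt]
\big(\sqrt p\,y'_v,\ \sqrt q\,y''_v,\ 0\big)&v\in T,\\[2pt]
\big(0,\ y''_v/\sqrt q,\ -\sqrt{p/q}\,\big)&v\in B.
\end{cases}
$$
The first two components of $\sum_v s_vy_v$ vanish by induction. The third is $(q\,s(A)-p\,s(B))/\sqrt{pq}=0$. This proves (1).

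Taking inner products gives
$$
\gamma_{uv}=\begin{cases}
\gamma'_{uv}/p&u,v\in A,\\
\gamma'_{uv}&u\in A,\ v\in T,\\
p\gamma'_{uv}+q\gamma''_{uv}&u,v\in T,\\
\gamma''_{uv}&u\in B,\ v\in T,\\
\gamma''_{uv}/q&u,v\in B,\\
0&u\in A,\ v\in B.
\end{cases}
$$
No edge joins $A$ to $B$, so (2) follows.

For (3), consider a pair $u\sim v$.

- Inside $A$ we have $1/\gamma_{uv}=p/\gamma'_{uv}$, and inside $B$ we have $1/\gamma_{uv}=q/\gamma''_{uv}$.
- Inside $T$, convexity gives $1/\gamma_{uv}\le p/\gamma'_{uv}+q/\gamma''_{uv}$.
- Between $A$ and $T$ we have $1/\gamma_{uv}\le p/\gamma'_{uv}+q$, because $\gamma'_{uv}\ge1$. There are at most $2ka$ such ordered pairs.
- Between $B$ and $T$ we have $1/\gamma_{uv}\le q/\gamma''_{uv}+p$. There are at most $2kb$ such ordered pairs.

Summing,
$$
\begin{aligned}
\sum_{u\sim v}\frac1{\gamma_{uv}}
&\le p(k^2+2ka+\ell^2)+q(k^2+2kb+\ell^2)+2qka+2pkb\\
&=k^2+2kx+\ell^2.\qquad\blacksquare
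\end{aligned}
$$

## 3. Certificates

For $t\ge0$ define
$$
f(t)=\max_{0\le w\le1}(2w-tw^2)=\begin{cases}2-t&t\le1,\\ 1/t&t\ge1.\end{cases}
$$
We use four properties of $f$.

- **(F1)** The function $t+f(t)$ is nondecreasing and is at least $2$.
- **(F2)** $f(t)\le1/t$ for $t>0$.
- **(F3)** If $\alpha,\beta>0$ and $\alpha+\beta=1$, then $f(s+t)\le f(s/\alpha^2)+f(t/\beta^2)$ for all $s,t\ge0$.
- **(F4)** If $0<\alpha\le1$, then $t+f(t/\alpha^2)\ge2\alpha$.

The first two follow from the explicit formula. For (F3), write
$$2w-(s+t)w^2=\Big(2\alpha w-\frac{s}{\alpha^2}(\alpha w)^2\Big)+\Big(2\beta w-\frac{t}{\beta^2}(\beta w)^2\Big).$$
For (F4), take $w=\alpha$ in the definition of $f$.

For $X>0$ put
$$C(X)=6k+\frac{\ell^2}{k}+\frac{k^3}{X^2}.$$

**Definition.** Let $G$ have excess $x\ge k$. A *certificate* for $G$ is a symmetric matrix $\Gamma$ with nonnegative entries, indexed by $V(G)$, such that
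$$
\Gamma\succeq\frac kx\,\mathbf 1\mathbf 1^{\mathsf T}
\qquad\text{and}\qquad
\operatorname{cost}(\Gamma):=\sum_{u,v}\Gamma_{uv}+\sum_{u\sim v}f(\Gamma_{uv})\le x\,C(x).
$$

By (F1), each pair $u\sim v$ contributes at least $2$ to the cost, so a certificate bounds the number of edges. The semidefinite condition is there to make the induction work.

The next lemma prepares one side of a separation for gluing. Its conclusion is the same for large and small sides.

**Lemma 5.** Let $H\in\mathcal F$, and let $V(H)$ be partitioned into $A$ and $T$, with $|A|=a\ge1$ and $|T|=k$. If $a\ge k$, assume that $H$ has a certificate. Let $X\ge\max(a,k)$ and $\alpha=a/X$. Let $d$ be the vector equal to $1$ on $A$ and to $\alpha$ on $T$.

Then there is a symmetric matrix $M$ with nonnegative entries such that $M\succeq\frac ka\,dd^{\mathsf T}$ and
$$
\Phi(M):=\sum_{u,v}M_{uv}
+\sum_{\substack{u\sim v\\ (u,v)\notin T\times T}}f(M_{uv})
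+\sum_{\substack{u\sim v\\ u,v\in T}}f\Big(\frac{M_{uv}}{\alpha^2}\Big)
\ \le\ a\,C(X).
$$

*Proof.* **Case 1: $a\ge k$.** Let $\Gamma$ be a certificate for $H$, and put $M_{uv}=d_ud_v\Gamma_{uv}$. Then $M$ has nonnegative entries and $M\succeq\frac ka dd^{\mathsf T}$.

We have $M_{uv}\le\Gamma_{uv}$ for all $u,v$. By (F1), a pair outside $T\times T$ therefore contributes no more to $\Phi(M)$ than to $\operatorname{cost}(\Gamma)$. A pair in $T\times T$ contributes exactly $(1-\alpha^2)\Gamma_{uv}$ less.

Applying $\Gamma\succeq\frac ka\mathbf 1\mathbf 1^{\mathsf T}$ to the indicator vector of $T$ gives $\sum_{u,v\in T}\Gamma_{uv}\ge k^3/a$. Hence
$$
\Phi(M)\le aC(a)-(1-\alpha^2)\frac{k^3}{a}
=6ka+\frac{\ell^2a}{k}+\frac{\alpha^2k^3}{a}=aC(X).
$$

**Case 2: $a<k$.** Put $\rho=a/k$ and $\theta=k/X$. Both lie in $(0,1]$, and $\alpha=\rho\theta$. By the intermediate value theorem there is $\tau\ge\alpha$ with
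$$(\tau-\alpha)^2=2\rho(1-\theta)\tau.\tag{1}$$
Apply Lemma 4 to $H$ with weight $1$ on $A$ and weight $\tau$ on $T$, and set
$$M_{uv}=\frac{d_ud_v\gamma_{uv}}{\rho}.$$
The entries are nonnegative. The matrix $M-\frac ka dd^{\mathsf T}$ is the Gram matrix of the vectors $d_vy_v/\sqrt\rho$, so it is positive semidefinite.

We first compute the sum of the entries of $M$. Let $y_A=\sum_{v\in A}y_v$ and $y_T=\sum_{v\in T}y_v$. Lemma 4 gives $y_A=-\tau y_T$. By (1),
$$
\frac1\rho\|y_A+\alpha y_T\|^2
=2(1-\theta)\tau\|y_T\|^2
=-2(1-\theta)\langle y_A,y_T\rangle.
$$
Also $\sum_vd_v=a(1+\theta)$. Therefore
$$
\sum_{u,v}M_{uv}=ak(1+\theta)^2+2(1-\theta)\sum_{u\in A,\,v\in T}(1-\gamma_{uv}).\tag{2}
$$

Next consider the terms of $\Phi(M)$ involving $f$. For a pair $u\sim v$ inside $A$ or inside $T$, the term is $f(\gamma_{uv}/\rho)$, which is at most $\rho/\gamma_{uv}$ by (F2). For a pair $u\sim v$ between $A$ and $T$, it is $f(\theta\gamma_{uv})$. Together with (2), this gives
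$$
\Phi(M)\le ak(1+\theta)^2+\rho\sum_{u\sim v}\frac1{\gamma_{uv}}+2\sum_{u\in A,\,v\in T}R_{uv},\tag{3}
$$
where
$$
R_{uv}=\begin{cases}
(1-\theta)(1-\gamma_{uv})+f(\theta\gamma_{uv})-\rho/\gamma_{uv}&u\sim v,\\
(1-\theta)(1-\gamma_{uv})&u\not\sim v.
\end{cases}
$$

We claim that $R_{uv}\le2-\theta-\rho$ in both cases. If $u\not\sim v$, then $\gamma_{uv}\ge0$ gives $R_{uv}\le1-\theta\le2-\theta-\rho$. If $u\sim v$, then $\gamma_{uv}\ge1$, and (F1) gives
$$\theta\gamma_{uv}+f(\theta\gamma_{uv})\le\gamma_{uv}+\frac1{\gamma_{uv}}.$$
Hence
$$R_{uv}\le1-\theta+\frac{1-\rho}{\gamma_{uv}}\le2-\theta-\rho.$$

Substituting this bound and part 3 of Lemma 4 into (3),
$$
\begin{aligned}
\Phi(M)&\le ak(1+\theta)^2+\rho(k^2+2ka+\ell^2)+2ak(2-\theta-\rho)\\
&=ak\big[(1+\theta)^2+(1+2\rho)+(4-2\theta-2\rho)\big]+\frac{a\ell^2}{k}\\
&=ak(6+\theta^2)+\frac{a\ell^2}{k}=aC(X).\qquad\blacksquare
\end{aligned}
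$$

**Proposition 6.** Every $G\in\mathcal F$ of excess $x\ge k$ has a certificate. Consequently, with $n=k+x$,
$$4e(G)+2n\le6kx+\frac{\ell^2x}{k}+\frac{k^3}{x}.\tag{4}$$

*Proof.* We use induction on $x$. If $x\le\ell$, then $x=\ell=k$. In this case $\Gamma=\mathbf 1\mathbf 1^{\mathsf T}$ is a certificate, since its cost is at most $2(2k)^2=kC(k)$.

Otherwise take a $k$-separation $(A,T,B)$. Put $a=|A|$, $b=|B|$, $\alpha=a/x$ and $\beta=b/x$. By induction, each side of excess at least $k$ has a certificate. So Lemma 5 applies to both sides with $X=x$.

Let $M',d'$ and $M'',d''$ be the resulting matrices and vectors, extended by zeros to $V(G)$. Put $\Gamma=M'+M''$. Its entries are nonnegative.

Since $\alpha+\beta=1$, we have $d'+d''=\mathbf 1$. For every vector $z$, the Cauchy–Schwarz inequality gives
$$
z^{\mathsf T}\Gamma z\ge\frac ka\langle d',z\rangle^2+\frac kb\langle d'',z\rangle^2\ge\frac kx\langle\mathbf 1,z\rangle^2.
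$$

A pair $u\sim v$ outside $T\times T$ belongs to exactly one side, and $\Gamma_{uv}$ is the entry of that side's matrix. For a pair in $T\times T$, (F3) gives
$$f(\Gamma_{uv})\le f(M'_{uv}/\alpha^2)+f(M''_{uv}/\beta^2).$$
Evaluating each $\Phi$ on its own side, we obtain
$$\operatorname{cost}(\Gamma)\le\Phi(M')+\Phi(M'')\le(a+b)C(x)=xC(x).$$
Thus $\Gamma$ is a certificate. Finally, (F1) gives $\operatorname{cost}(\Gamma)\ge2(2e(G)+n)$, which proves (4). $\blacksquare$

## 4. Proofs of Theorems 1 and 2

*Proof of Theorem 1.* Take $\ell=1$, and let $x=n-k$.

**Part 2.** Inequality (4) rearranges to
$$4e(G)\le(6k-2)x+\frac xk-2k+\frac{k^3}{x}=(6k-2)x+\frac{(k^2-x)^2}{kx}.$$

**Part 1.** We use induction on $x\ge k^2$. The case $x=k^2$ follows from part 2. Suppose $x>k^2$, and take a $k$-separation $(A,T,B)$. Write $e(T)$ for the number of edges inside $T$.

Let $H=G[A\cup T]$, $a=|A|$ and $\alpha=\min(1,a/k^2)$. We claim that
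$$e(H)\le\frac{3k-1}{2}\,a+(1-\alpha)e(T).\tag{5}$$
If $a\ge k^2$, this is the induction hypothesis.

If $a<k^2$, apply Lemma 5 with $X=k^2$. Proposition 6 supplies the certificate if one is needed. In $H$ there are $2(e(H)-e(T))+a$ pairs $u\sim v$ outside $T\times T$, and each contributes at least $2$ to $\Phi(M)$ by (F1). There are $2e(T)+k$ such pairs in $T\times T$, and each contributes at least $2\alpha$ by (F4). All other contributions are nonnegative. Hence
$$
4\big(e(H)-e(T)\big)+2a+4\alpha e(T)+2\alpha k\le aC(k^2)=6ka+\frac{2a}{k}.
$$
Since $2\alpha k=2a/k$, this is (5).

The same inequality holds for the other side, with $\beta=\min(1,|B|/k^2)$. As $|A|+|B|>k^2$, we have $\alpha+\beta\ge1$. Adding the two inequalities and subtracting $e(T)$,
$$e(G)\le\frac{3k-1}{2}\,x+(1-\alpha-\beta)e(T)\le\frac{3k-1}{2}\,x.$$

**Part 3.** This is trivial if $n<2k$, and follows from part 1 if $x\ge k^2$. If $k\le x<k^2$, part 2 gives
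$$2e(G)\le(3k-1)x+\frac{k^2}{2}<(3k-1)n.\qquad\blacksquare$$

*Proof of Theorem 2.* Take $\ell=\sigma k$. A counterexample $G$ belongs to $\mathcal F$ and has $n\ge3k$ vertices. By (4),
$$2e(G)+n\le\Big(3+\frac{\sigma^2}{2}\Big)k(n-k)+\frac{k^2}{2}<\Big(3+\frac{\sigma^2}{2}\Big)kn.$$
This contradicts the assumption on the average degree. $\blacksquare$

**A quadratic threshold is necessary in Theorem 1.** Let $k\ge4$ and $r=\lfloor k/2\rfloor-1$. Let $T$ be a set of $k$ vertices spanning a matching of $\lfloor k/2\rfloor$ edges. Join $T$ completely to $r$ disjoint copies of $K_k$ minus an edge. The resulting graph has $n=k\lfloor k/2\rfloor$ vertices and $\frac{3k-1}{2}(n-k)+1$ edges.

Since $|T|=k$, a $(k+1)$-connected subgraph would meet only one of the copies, say $W$. Since $|W|=k$, it would meet only one component of the graph on $T$. It would therefore have at most $k+2$ vertices, and so would be a $K_{k+2}$ containing $W$. This is impossible, because $W$ misses an edge.

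## 5. Partitions

We use the standard fact that adding a vertex with at least $k+1$ neighbours to a $(k+1)$-connected graph preserves $(k+1)$-connectivity.

*Proof of Theorem 3.* We prove the following statement by induction on $n$. The theorem is the case $D=\delta-k+1$.

> Let $D$ be a positive integer, and let $G$ have $n\ge1$ vertices and minimum degree at least $D+k-1$. Put $\mu=(n-k)/D$. If $D>k\mu$, then $V(G)$ has a partition into at most $\mu$ sets inducing $(k+1)$-connected graphs.

Since $n\ge D+k$, we have $\mu\ge1$ and $D>k$.

**Step 1: removing a large subgraph.** This step follows the treatment of $k=1$ in [2]. Suppose $G$ has a $(k+1)$-connected subgraph on at least $2D-k$ vertices, and let $S$ be the vertex set of a largest one. If $S=V(G)$, we are done.

Otherwise every vertex outside $S$ has at most $k$ neighbours in $S$. So $G-S$ has minimum degree at least $(D-k)+k-1$. Since $D>k\mu$, we have
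$$n-|S|-k\le\mu D-2D+k\le(\mu-1)(D-k)$$
and $D-k>k(\mu-1)$. Induction, with $D-k$ in place of $D$, partitions $G-S$ into at most $\mu-1$ parts. Adding $S$ finishes this case.

We may therefore assume that
$$\text{every $(k+1)$-connected subgraph has fewer than $2D-k$ vertices.}\tag{6}$$

**Step 2: constructing at most $\mu$ bags.** We maintain a family of vertex sets, called *bags*, and a set $Z$ of *marked* vertices. For a bag $L$, put $P(L)=L\setminus Z$. Start with the single bag $V(G)$ and $Z=\emptyset$. Apply the following operations for as long as possible.

- *Prune.* If a marked vertex $z\in L$ has at most $k$ neighbours in $P(L)$, delete $z$ from $L$. It remains marked.
- *Split.* If no pruning is possible and some $G[L]$ has a $k$-separation $(A,T,B)$, replace $L$ by $A\cup T$ and $B\cup T$, and mark all vertices of $T$.

At all times, the sets $P(L)$ partition $V(G)\setminus Z$, and no edge joins two of them. They also stay nonempty. Indeed, just before a split, a marked vertex of $A$ has more than $k$ unmarked neighbours in $A\cup T$, so it has one in $A$. The same holds for $B$.

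Call an edge $vz$ *lost at $L$* if $v\in P(L)$ and $z\notin L$. A split never separates a vertex that stays unmarked from a neighbour in its bag. So $z$ was pruned from $L$ or from an ancestor of $L$, at a time when $v$ was one of its at most $k$ unmarked neighbours in that bag. This has two consequences:

- each pruning accounts for at most $k$ lost edges;
- each vertex outside $L$ has at most $k$ neighbours in $P(L)$.

Suppose there are currently $m$ bags and there have been $\Delta$ prunings. Then
$$|Z|\le k(m-1),\qquad\sum_L|L|=n+k(m-1)-\Delta.$$
We claim that $m\le\mu$ throughout. This holds initially, and $m$ increases by one at a time, so in proving it we may assume $m\le\mu+1$. Then $|Z|\le k\mu<D$. The closed neighbourhood of a vertex of $P(L)$ lies in $P(L)\cup Z$, so
$$|P(L)|\ge D+k-|Z|>k.$$
Let $\lambda(L)$ be the number of edges lost at $L$. Averaging degrees over $P(L)$ gives $D+k\le|L|+\lambda(L)/k$. Sum this over the bags and use $\sum_L\lambda(L)\le k\Delta$. We obtain
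$$m(D+k)\le n+k(m-1),$$
which says that $m\le\mu$.

The process therefore terminates. From now on, $m$, $Z$ and the bags refer to the final state. We have
$$D>km,\qquad|Z|<D-k,\qquad|P(L)|>2k.\tag{7}$$
Each $G[L]$ has at least $k+2$ vertices and no $k$-separation, so it is $(k+1)$-connected. By (6), $|L|<2D-k$.

**Step 3: making the bags disjoint.** Every nonempty family $\mathcal I$ of bags satisfies
$$\Big|\bigcup_{L\in\mathcal I}L\Big|\ge k+\sum_{L\in\mathcal I}(|L|-k).$$
This follows by induction on $|\mathcal I|$. If $|\mathcal I|\ge2$, the split of the last common ancestor divides $\mathcal I$ into two nonempty families whose unions share at most $k$ vertices.

By Hall's theorem, we can choose pairwise disjoint subsets of the bags, taking $|L|-k$ vertices from each bag $L$. No other bag meets $P(L)$, so we may add $P(L)$ to the subset chosen from $L$. This gives disjoint sets $Q(L)$ with
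$$P(L)\subseteq Q(L)\subseteq L,\qquad|L\setminus Q(L)|\le k.$$

We claim that each $G[Q(L)]$ is $(k+1)$-connected. It has at least $k+2$ vertices by (7), so otherwise it has a $k$-separation $(A,T,B)$. As no pruning is possible, the sets $A_0=A\setminus Z$ and $B_0=B\setminus Z$ are nonempty.

Put $Y=Z\setminus L$ and $h=|Y|$. Let $\lambda_A$ and $\lambda_B$ be the average numbers of neighbours in $Y$ of the vertices of $A_0$ and $B_0$, respectively. At most $kh$ edges join $Y$ to $P(L)$, so
$$\lambda_A\le\min\big(h,\ kh/|A_0|\big).$$
The closed neighbourhood of a vertex of $A_0$ lies in $A_0\cup T\cup(Z\cap L)\cup Y$. Hence
$$D+k\le|A_0|+k+(|Z|-h)+\lambda_A,$$
and (7) gives $|A_0|+\lambda_A>k+h$.

The bound $\lambda_A\le h$ now gives $|A_0|>k$. The bound $\lambda_A\le kh/|A_0|$ gives $(|A_0|-k)(|A_0|-h)>0$. Thus $|A_0|>h$, and likewise $|B_0|>h$. It follows that
$$\lambda_A+\lambda_B\le\frac{kh}{h+1}<k.$$

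Let $R=L\setminus(A\cup B)$, so that $|R|\le2k$. Averaging degrees over $A_0$ and over $B_0$ once more,
$$D+k\le|A|+|R|+\lambda_A,\qquad D+k\le|B|+|R|+\lambda_B.$$
Adding these gives $2D+2k<|L|+3k$. This contradicts $|L|<2D-k$ and proves the claim.

**Step 4: covering the remaining vertices.** Start with the $m$ parts $Q(L)$. As long as some uncovered vertex has more than $k$ neighbours in a part, add it to that part. The parts remain $(k+1)$-connected.

Let $U\subseteq Z$ be the set left uncovered, and suppose $U\ne\emptyset$. By (7), the minimum degree is at least $km+k$. If $|U|\le k$, a vertex of $U$ has degree at most $km+k-1$, which is impossible. So $|U|>k$.

For $z\in Z$, let $t(z)\ge1$ be the number of splits whose separator contained $z$. Choose $z\in U$ with $t=t(z)$ as small as possible. Then
$$k(m-1)=\sum_{z'\in Z}t(z')\ge|Z|+k(t-1),$$
so $|Z|\le k(m-t)$.

The number of prunings of $z$ plus the number of final bags containing $z$ equals $t+1$. Each pruning accounts for at most $k$ lost edges at $z$. For each final bag $L$ containing $z$, there are at most $k$ neighbours of $z$ in $P(L)$, because $P(L)$ lies in one part. So $z$ has at most $k(t+1)$ unmarked neighbours, and
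$$\deg z\le k(t+1)+|Z|-1\le km+k-1.$$
This is again impossible. Thus $U=\emptyset$, and we have the required partition into $m\le\mu$ parts. $\blacksquare$

**An additive term of order $k$ is necessary.** Let $k\ge3$ and $m\ge3$. Take $m$ disjoint cliques of order $km-k+2$, and join a set $S$ of $k-1$ further vertices completely to all of them. Add a vertex $v$ with exactly $k$ neighbours in each clique and no others.

This graph has $n=k+m(km-k+2)$ vertices and minimum degree $\delta=km$. Hence
$$\delta^2-kn=k\big(m(k-2)-k\big)\ge0.$$
Since $|S\cup\{v\}|=k$, a $(k+1)$-connected subgraph meets only one of the cliques. It cannot contain $v$, which would have degree at most $k$ in it. So the graph has no partition into $(k+1)$-connected subgraphs, although $\delta\ge\sqrt{kn}$.

As $m\to\infty$, we have $\delta-\sqrt{kn}\to(k-2)/2$. The conjecture of [2] therefore needs an additive correction of order $k$ in the degree, and Theorem 3 shows that such a correction suffices.
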